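\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Spec}{\mathrm{Spec}}

\title{Companions on normal varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

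\begin{document}

\begin{abstract}
We prove Deligne's conjecture on $\ell$-adic companions for normal projective varieties over finite fields of large characteristic, and more generally for tame sheaves on normal varieties. The excluded characteristics depend on a bounded family containing the variety, and not on the sheaf or its rank. The result follows from the independence of $\ell$, in large characteristic, of the space of sections of a tame semisimple compatible system over an arbitrary singular subvariety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $\Qb\subset\CC$ be the field of algebraic numbers. If $\lambda$ is a place of $\Qb$ above a prime $\ell$, we write $\Qb_\lambda$ for the algebraic closure of $\Q_\ell$ in the corresponding completion. A $\Qb_\lambda$-sheaf and a $\Qb_{\lambda'}$-sheaf are \textit{compatible} if their Frobenius characteristic polynomials at each closed point have coefficients in $\Qb$ and are equal.

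In \cite[1.2.10]{De80}, Deligne considers an irreducible lisse sheaf with determinant of finite order on a connected normal variety over a finite field of characteristic $p$. He conjectures that it has a \textit{companion}, i.e.\ a compatible lisse sheaf, at every place $\lambda'$ prime to $p$. This was proved by L.~Lafforgue \cite{La} for curves and by Drinfeld \cite{Dr} for smooth varieties. Drinfeld also showed that the gluing theorem used in his proof is false for normal surfaces. D'Addezio \cite{DA} studied the remaining obstruction and removed it for certain singular varieties.

We call a lisse sheaf \textit{tame} if its pullback to any smooth curve is tamely ramified at infinity. Our main result imposes no condition on the singularities beyond normality.

\begin{teo}\label{main} Let $X\to T$ be a separated morphism of schemes of finite type over $\Z$. There is an integer $N\geq1$ with the following property. Let $k$ be a finite field of characteristic $p\nmid N$, and let $\Spec(k)\to T$ be a point whose fiber $X_k$ is normal. Then every irreducible tame lisse sheaf with determinant of finite order on a connected component of $X_k$ has a companion at every place prime to $p$.
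\end{teo}

The companions are compatible with the given sheaf at all closed points, including the singular ones. Tameness is automatic on a proper variety, so the universal family of systems of equations gives the following.

\begin{cor} For all $n,d$ there is $p_0(n,d)$ such that Deligne's conjecture on $\ell$-adic companions holds, in every rank, for every normal closed subscheme of $\mathbb{P}^n_k$ defined by equations of degree at most $d$ over a finite field $k$ of characteristic $p>p_0(n,d)$.
\end{cor}

\subsection{} The difficulty is one met throughout the theory of compatible systems. Gabber \cite{Fu} proved that compatibility over a finite field survives the six operations. Guignard \cite{Gu}, addressing a problem of Illusie \cite{Il}, constructed categories of families of complexes of geometric origin which are stable under these operations. In both cases the independence of $\ell$ obtained concerns alternating sums of cohomology sheaves. To descend a companion from a resolution of singularities, one needs it for a single group: the sections over a fiber. These depend on how the sheaf is glued along the components of the fiber, and the Frobenius traces on the fiber do not record this gluing.

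\begin{teo}\label{sections} Let $T$ be a scheme of finite type over $\Z$, let $Y\to T$ be smooth and quasi-projective, and let $g:Z\to Y$ be separated of finite type. There is an integer $N\geq 1$ with the following property. Let $\Spec(k)\to T$ be a point with values in a finite field of characteristic $p\nmid N$. Let $L,L'$ be compatible lisse sheaves on $Y_k$, at places prime to $p$, which are tame and geometrically semisimple. Then Frobenius has the same characteristic polynomial on
$$H^0(Z_{\kb},g^*L)\qquad\text{and}\qquad H^0(Z_{\kb},g^*L').$$
\end{teo}

The sheaves are not assumed to be of geometric origin. For sheaves on arithmetic schemes the tameness hypothesis disappears.

\begin{cor}\label{arith} Let $Y$ be smooth and quasi-projective over $\Z$, let $g:Z\to Y$ be separated of finite type, and let $f:Z\to T$ be a proper morphism to a scheme of finite type over $\Z$. There is an integer $N\geq1$ with the following property. Let $L$ and $L'$ be lisse $\ell$-adic and $\ell'$-adic sheaves on $Y[1/\ell\ell']$, compatible and semisimple on $Y_{\Qb}$. Then the underived direct images $f_*g^*L$ and $f_*g^*L'$ are compatible on $T[1/N\ell\ell']$.
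\end{cor}

\subsection{} The integer $N$, which we do not make explicit, serves only to ensure that $p$ is odd and that a certain diagram of varieties lifts to characteristic $0$, cf.\ Theorem \ref{lifted}. We do not treat varieties without such a lift, wildly ramified sheaves, or cohomology groups of higher degree.

\subsection{} The gluing data generate an algebra of operators, and the proof consists in showing that its traces do not depend on $\lambda$. Harmonic metrics on a complex lift show that the algebra acts semisimply and that its traces take finitely many values as $\lambda$ varies. We then realize the operators as intersection matrices of curves on a double cover of a surface. The determinant of such a matrix is computed modulo squares by a Frobenius element on the orthogonal complement of the curves, so it agrees modulo squares with a global number. Chebotarev's theorem, applied to the field of \textit{coefficients}, finally forces the finitely many values to coincide.

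Several ingredients are borrowed. Harmonic metrics are used to control monodromy along reducible subvarieties in work on the Shafarevich conjecture \cite{KR,Ey}. Companions are compared with complex local systems through tame specialization in \cite{EG}. The computation of a discriminant from an isometry is classical \cite{Za}. The fourth moment method, including Larsen's alternative, is taken from Katz \cite{Ka}.

\subsection{} Section \ref{compat} recalls what we need on compatible systems and defines the algebra of a diagram. Section \ref{lift} studies this algebra for liftable diagrams. The discriminants of double covers are computed in Section \ref{discr}, and the density argument is given in Section \ref{net}. The theorems above are proved in Section \ref{indep}.

\section{Compatible systems\label{compat}}

We fix a finite field $k$ of odd characteristic $p$ and cardinality $q$, and write $k_m\subset\kb$ for its extension of degree $m$. Smooth schemes over $k$ or $\kb$ are assumed quasi-projective. Places of number fields are nonarchimedean and prime to $p$, and $\mathbb{L}$ is the set of such places of $\Qb$. The word \textit{pure} means pure of weight $0$.

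\subsection{\label{recall}} A \textit{compatible system} on a smooth $k$-scheme $Y$ is a family $L=(L_\lambda)_{\lambda\in\mathbb{L}}$ of pairwise compatible lisse sheaves whose Frobenius polynomials have coefficients in one number field. We write $t_m$ for its trace function on $Y(k_m)$. We use the following results.
\begin{enumerate}
\item An irreducible lisse sheaf with determinant of finite order on a smooth connected $k$-scheme belongs to a pure compatible system of irreducible sheaves \cite{La,De12,Dr}. If one member is tame, all are \cite[9.8]{De73}. On the complement of a strict normal crossings divisor in a smooth projective scheme, tameness is the same as tameness along that divisor \cite{KS}.
\item A pure lisse sheaf on a smooth scheme is geometrically semisimple \cite[3.4.1]{De80}.
\item The intermediate extensions of compatible pure lisse sheaves are pure and compatible (Gabber, \cite[Th.~3]{Fu}).
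\end{enumerate}

Let $L$ be pure, and let $Y$ have pure dimension $d$. Then $H^0(Y_{\kb},L_\lambda)(-d)\simeq H^{2d}_c(Y_{\kb},L_\lambda)$, and the other compactly supported cohomology groups have weights $<2d$. So the characteristic polynomial of the geometric Frobenius $\varphi$ on $H^0(Y_{\kb},L_\lambda)$ is independent of $\lambda$, and
\begin{equation}\label{mean}
q^{-md}\sum_{y\in Y(k_m)}t_m(y)=\Tr(\varphi^m\,|\,H^0(Y_{\kb},L_\lambda))+O(q^{-m/2}).
\end{equation}
Suppose $Y$ geometrically connected, and apply this to $L\otimes L^\vee$, whose trace function is $|t_m|^2$. We find that geometric irreducibility is independent of $\lambda$, and that it implies $t_m\neq0$ for all large $m$.

\subsection{\label{diagram}} A \textit{diagram} consists of smooth $k$-schemes and morphisms
$$d_0,d_1:Z_1\rightrightarrows Z_0,\qquad g:Z_0\to Y,\qquad gd_0=gd_1.$$
Let $(Z^i)_{i\in I}$ be the connected components of $Z_{0,\kb}$. A connected component of $Z_{1,\kb}$, sent into $Z^i$ by $d_0$ and into $Z^j$ by $d_1$, defines two \textit{oriented edges} $e:i\to j$ and $\bar e:j\to i$.

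Let $L$ be a pure compatible system on $Y$, and set
$$M_\lambda=H^0(Z_{0,\kb},g^*L_\lambda)=\bigoplus_{i}M_{i,\lambda},\qquad M_{i,\lambda}=H^0(Z^i,g^*L_\lambda).$$
By semisimplicity, the constant sheaf $M_{i,\lambda}$ is canonically a direct factor of $g^*L_\lambda$ on $Z^i$. For $e:i\to j$, let
$$u_e:M_{i,\lambda}\to M_{j,\lambda}$$
be evaluation at a point of the component defining $e$, followed by the projection onto $M_{j,\lambda}$. This is a stalk of a morphism of constant sheaves, so it does not depend on the point. We extend $u_e$ by zero to $M_\lambda$, and write $1_i$ for the projector onto $M_{i,\lambda}$.

The \textit{algebra of the diagram} is the $\Qb$-subalgebra
$$\Ac\subset\prod_{\lambda\in\mathbb{L}}\End(M_\lambda)$$
generated by the $1_i$, the $u_e$ and $\varphi$. By \ref{recall}, the element $\varphi$ is killed by a polynomial over $\Qb$ with nonzero constant term. Conjugation by $\varphi$ permutes the $1_i$ and the $u_e$. Hence $\Ac$ is spanned by the elements $\varphi^mw$, where $w=u_{e_l}\cdots u_{e_1}1_i$ is the operator of a path, and where $m$ may be restricted to any sufficiently long interval of integers.

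\begin{lem}\label{bertini} Let $W$ be a smooth connected $\kb$-scheme and let $V$ be a lisse sheaf on $W$. Let $C$ be a finite reduced $\kb$-scheme (resp.\ a curve whose only singularities are nodes). Any morphism $C\to W$ factors through a closed immersion of $C$ into a smooth connected curve (resp.\ surface) over $W$ on which $V$ has the same monodromy group as on $W$.
\end{lem}

The monodromy group is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. It is therefore enough that one given connected finite \'etale cover of $W$ remain connected. Embed $C$ as a closed subscheme of an open subset of $W\times\mathbb{P}^n$, with $n$ large, and cut repeatedly by general hypersurfaces of large degree containing $C$. The sections are smooth down to dimension $1$ (resp.\ $2$) by \cite{AK}. Each linear system defines an immersion outside $C$, so the cover remains irreducible by \cite[6.3]{Jo}.

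\section{Liftable diagrams\label{lift}}

\subsection{\label{good}} Let $\Ow$ be the ring of Witt vectors of $\kb$, and fix an embedding $\Ow\to\CC$. An $\Ow$-scheme is \textit{good} if it is the complement of a relative strict normal crossings divisor in a smooth projective $\Ow$-scheme. A diagram is \textit{liftable} if its base change to $\kb$ is the special fiber of a diagram $\mathcal{Z}_1\rightrightarrows\mathcal{Z}_0\to\mathcal{Y}$ of good $\Ow$-schemes.

A good scheme $\mathcal{X}$ and its two fibers $\mathcal{X}_{\kb}$, $\mathcal{X}_\CC$ have the same connected components. If $\mathcal{X}$ is connected, then $\pi_1(\mathcal{X})$ is the tame fundamental group of $\mathcal{X}_{\kb}$, and is a quotient of $\pi_1(\mathcal{X}_\CC)$; see \cite[XIII 2.10]{SGA1} and \cite[App.~A]{LO}.

We also use the following theorem of Mochizuki \cite[Part 5]{Mo}, which extends work of Corlette and Jost--Zuo. A complex local system on a smooth quasi-projective complex variety is semisimple if and only if it carries a tame pure imaginary pluriharmonic metric. Such metrics are stable under pullback by algebraic morphisms. For such a metric the local system is an orthogonal sum of simple local systems, and on a simple local system the metric is unique up to a positive scalar.

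\begin{prop}\label{finite} Consider a liftable diagram with $Y$ geometrically connected, and a tame pure compatible system $L$ on $Y$.
\begin{enumerate}
\item The algebra $\Ac$ has finite dimension over $\Qb$.
\item Some element $\Pi$ of $\Ac$ commutes with $\varphi$ and acts on every $M_\lambda$ as a projector onto $\ker(d_0^*-d_1^*)$.
\end{enumerate}
\end{prop}

Let $\rho$ be any semisimple complex local system on $\mathcal{Y}(\CC)$ of the same rank as $L$. Its pullbacks are semisimple, so the construction of \ref{diagram} gives a space $M(\rho)=\bigoplus M_i(\rho)$ with operators $1_i,u_e$. Choose a metric on $\rho$ as in \ref{good}. On each component of $\mathcal{Z}_0(\CC)$, the constant part is orthogonal to its canonical complement and carries a constant metric. Thus $M(\rho)$ is a Hermitian space in which $u_e$ has norm at most $1$ and has adjoint $u_{\bar e}$. The operator
$$\Delta=\sum_{e:i\to j}(1_i-u_e)$$
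is self-adjoint and satisfies
$$\langle\Delta v,v\rangle=\sum_z\|(d_0^*v-d_1^*v)(z)\|^2,$$
where $z$ runs over one point in each component of $\mathcal{Z}_1(\CC)$. So $\Delta$ is semisimple, and its kernel is $\ker(d_0^*-d_1^*)$.

The semisimple representations form a constructible subset of the representation variety of $\pi_1(\mathcal{Y}(\CC))$. For a path $w$, the function $\rho\mapsto\Tr(w\,|\,M(\rho))$ is defined by linear algebra from finitely many monodromy matrices. Its graph is thus constructible and stable under $\mathrm{Aut}(\CC)$. Its image is a constructible subset of $\CC$, bounded by the norm estimate above, hence finite. Being stable under $\mathrm{Aut}(\CC)$, it lies in $\Qb$. Finitely many traces determine a semisimple module of bounded dimension over a finitely generated algebra \cite{Pr}. The modules $M(\rho)$ are semisimple, since the operators are stable under adjunction. They therefore fall into finitely many isomorphism classes, all defined over $\Qb$.

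For each $\lambda$, choose an isomorphism of $\Qb$-algebras $\Qb_\lambda\simeq\CC$. By \ref{good}, the sheaf $L_\lambda$ extends to $\mathcal{Y}$ and yields a semisimple local system $\rho_\lambda$. Evaluating at an $\Ow$-point of each component of $\mathcal{Z}_1$, we get an isomorphism $M_\lambda\simeq M(\rho_\lambda)$ which respects the $1_i$, the $u_e$ and the kernel of $d_0^*-d_1^*$. Hence the $1_i$ and the $u_e$ generate a finite dimensional subalgebra of $\Ac$, and (1) follows from \ref{diagram}.

The element $\Delta$ of $\Ac$ commutes with $\varphi$, and has finitely many eigenvalues on all the $M_\lambda$ together. We obtain (2) with $\Pi=Q(\Delta)$, where $Q$ is a polynomial over $\Qb$ which vanishes at the nonzero eigenvalues and satisfies $Q(0)=1$.

\section{Discriminants of double covers\label{discr}}

Let $E$ be a number field. An \textit{orthogonal $E$-system} is a family $(V_\lambda)$ of pure lisse $E_\lambda$-sheaves, each with a nondegenerate symmetric pairing $b$, whose Frobenius polynomials have coefficients in $E$ and are independent of $\lambda$. It is indexed by all places of $E$ prime to $p$, unless a subset is specified. The discriminant of a quadratic space is its Gram determinant modulo squares. A family of elements of the groups $E_\lambda^\times/E_\lambda^{\times2}$ is \textit{global} if it comes from one element of $E^\times$.

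\begin{lem}\label{moment} Let $(\Uc_\lambda)_{\lambda\in\Lambda}$ be an orthogonal $E$-system of even rank on a smooth geometrically connected $k$-scheme $B$. Assume that
$$\limsup_m\frac{1}{|B(k_m)|}\sum_{f\in B(k_m)}|t_m(f)|^4\leq3.$$
Then the discriminants of the stalks of the $\Uc_\lambda$ form a global family.
\end{lem}

We may suppose the rank positive. If $a$ is an invertible skew-adjoint endomorphism of a quadratic space, then $b(a\,\cdot,\cdot)$ is alternating and has square determinant. Hence $\disc(b)=\det(a)$ modulo squares, and it is enough to find such an $a$ whose determinant lies in $E$ and is independent of $\lambda$.

Let $G$ be the Zariski closure of the geometric monodromy group of $\Uc_\lambda$ over $\overline{E}_\lambda$. The traces are real, and the eigenvalues in \eqref{mean} have absolute value $1$. Applying \eqref{mean} to $\Uc_\lambda^{\otimes4}$ therefore gives $\dim\End_G(\Uc_\lambda^{\otimes2})\leq3$. So the three summands of
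$$\Uc_\lambda^{\otimes2}=1\oplus\mathrm{Sym}^2_0\oplus{\textstyle\bigwedge^2}$$
are irreducible and pairwise nonisomorphic. In particular each $\Uc_\lambda$ is geometrically absolutely irreducible. Moreover $\mathrm{Lie}(G)$ is a submodule of $\bigwedge^2$, so $G$ contains the special orthogonal group or is finite. We apply this alternative at one place.

In the first case, Chebotarev's theorem gives a Frobenius element $F$ with no eigenvalue $\pm1$, and we take $a=F-F^{-1}$ at all places.

In the second case, the arithmetic monodromy group $\Gamma$ normalizes a finite irreducible subgroup of an orthogonal group, so it is finite. By Chebotarev's theorem, all the $\Uc_\lambda$ come from one irreducible $E$-valued character of $\Gamma$. By Burnside's theorem, the $\gamma-\gamma^{-1}$ for $\gamma\in\Gamma$ span the skew-adjoint endomorphisms. The rank being even, some rational combination of them is invertible, and we take it for $a$.

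\subsection{\label{surface}} Let $S$ be a smooth projective geometrically connected surface, with a strict normal crossings divisor $\partial+C$, and set $U=S\setminus\partial$. We allow finite extensions of $k$ in what follows. In particular the components $(C_i)_{i\in I}$ of $C$ are geometrically connected. Let $V$ be an orthogonal $E$-system on $U$ which is tame, of even rank and geometrically absolutely irreducible. We often omit $\lambda$ from the notation.

The space $M=\bigoplus_iH^0((C_i\cap U)_{\kb},V)$ carries the nondegenerate form $b$. Each node of $C$ defines two mutually adjoint operators $u_e,u_{\bar e}$ on $M$, as in \ref{diagram}. Let $A$ be the sum of all these operators.

Let $\Kc$ be the intermediate extension of $V$ to $S$, shifted so that it restricts to $V$ on $U$. Its cohomology sheaves are lisse and tame on the strata of $\partial$. By Abhyankar's lemma, on the strict henselization at a smooth point of $\partial$, it is a sheaf pulled back along a local equation of $\partial$.

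\subsection{\label{cover}} Let $\Lc$ be an ample globally generated line bundle such that the sections of $\Lc^2$, and those of $\Lc^2(-C)$, surject onto their restrictions to any subscheme of length at most $4$. Let $B\subset H^0(S,\Lc^2)$ be the open set of sections $f$ whose divisor $D_f$ is smooth and transversal to the strata of $\partial$. Let $\pi:S_f\to S$ be the double cover obtained by extracting a square root of $f$. The surface $S_f$ is smooth, and $\pi^*\Kc$ is the intermediate extension of $\pi^*V$. We have
\begin{equation}\label{euler}
\chi(S_f,\pi^*\Kc)=2\chi(S,\Kc)-\chi(D_f,\Kc)\equiv0\pmod2.
\end{equation}
The congruence follows from the Grothendieck--Ogg--Shafarevich formula, since $D_f$ meets each component of $\partial$ in an even number of points.

Choose a section $\gamma$ of $\Lc$ which vanishes on no component of $C$ and at no singular point of $\partial+C$. Set
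$$B_C=B\cap\left(\gamma^2+H^0(S,\Lc^2(-C))\right).$$
This set is not empty. Indeed, Bertini's dimension count applies outside $C$, and a general member of the affine space has nonzero differential at the finitely many zeros of $\gamma$ on $C$. For $f$ in $B_C$, the square roots $\pm\gamma$ split $\pi^{-1}(C)$ into two copies $C^+$, $C^-$ of $C$, which meet only above the zeros of $\gamma$. We have $C_i^+\cdot C_i^-=\deg(\Lc_{|C_i})$ and $C_i^+\cdot(C_i^++C_i^-)=C_i^2$. Thus
\begin{equation}\label{self}
(C_i^+-C_i^-)^2=-2r_i,\qquad\text{where }r_i=2\deg(\Lc_{|C_i})-C_i^2.
\end{equation}
We write $R$ both for the tuple $(r_i)$ and for the operator $\sum r_i1_i$ on $M$.

\begin{prop}\label{global} In the situation of \ref{surface} and \ref{cover}, assume that $\chi(S,\Kc)$ and $\dim M$ are even. Then the family
$$\disc(M_\lambda,b)\det(R-A_\lambda),$$
indexed by the set $\Lambda$ of places where the determinant is nonzero, is global.
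\end{prop}

The proof has four steps.

\begin{enumerate}
\item For $f$ in $B$, let $\Vc_f$ be the anti-invariant part of $H^2(S_{f,\kb},\pi^*\Kc)(1)$. The anti-invariant cohomology is the compactly supported cohomology of a quadratic twist of $\Kc$ on the affine surface $S\setminus D_f$. By Artin vanishing, and by Poincar\'e duality on $S_f$, it is concentrated in degree $2$.

The $\Vc_f$ form a lisse sheaf on $B$. Indeed, on each stratum we are taking the cohomology of a tame sheaf on the complement of a relative normal crossings divisor, cf.\ \cite[App.\ to Th.\ finitude]{SGA412}. This sheaf is pure and carries the symmetric intersection pairing. Its rank $\chi(S_f,\pi^*\Kc)-\chi(S,\Kc)$ is even. With $Q=q^m$ and $\eta$ the quadratic character of $k_m$, extended by zero, its trace at $f\in B(k_m)$ is
\begin{equation}\label{trace}
Q^{-1}\sum_{y\in S(k_m)}t_\Kc(y)\,\eta(f(y)).
\end{equation}
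By \ref{recall}(3), the family $\Vc$ is an orthogonal $E$-system.

\item Let $f$ be in $B_C$. The curves $C_i^\pm$ are transversal to the boundary. By the local description of $\Kc$, their inclusions $\iota$ satisfy $\iota^!\pi^*\Kc\simeq\iota^*\pi^*\Kc(-1)[-2]$. The Gysin maps thus send a section $v$ of $V$ over $C_i\cap U$ to a class
$$[C_i^+]v-[C_i^-]v\in\Vc_f.$$
This defines a morphism from the geometrically constant sheaf $M$ to $\Vc$ on $B_C$. Each node of $C$ has one preimage on $C^+$ and one on $C^-$. Together with \eqref{self}, this shows that the intersection pairing pulls back to
$$(v,v')\mapsto-2b((R-A)v,v').$$
For $\lambda$ in $\Lambda$ we obtain an orthogonal decomposition $\Vc_\lambda=M_\lambda\oplus\Uc_\lambda$ on $B_C$. Here $(\Uc_\lambda)_{\lambda\in\Lambda}$ is an orthogonal $E$-system of even rank.

\item By \eqref{mean}, the points of $C$ contribute $\Tr(\varphi^m|M)+O(Q^{-1/2})$ to \eqref{trace}. So the trace of $\Uc$ at $f\in B_C(k_m)$ is $X(f)+O(Q^{-1/2})$, uniformly in $f$, where
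$$X(f)=Q^{-1}\sum_{y\notin C}t_\Kc(y)\,\eta(f(y)).$$
Let $f$ be uniformly distributed among the $k_m$-points of the whole affine space $\gamma^2+H^0(S,\Lc^2(-C))$. The variables $\eta(f(y))$, for $y\notin C$, are symmetric and bounded by $1$, and any four of them are independent. Expanding the fourth power, we see that the mean of $|X|^4$ is at most
$$3\Big(Q^{-2}\sum_{y\notin C}|t_\Kc(y)|^2\Big)^2.$$
The points of $\partial$ contribute $O(Q)$ to this sum, by purity. Since $V$ is geometrically irreducible, the bound tends to $3$ by \eqref{mean}. As $B_C$ is dense in the affine space and $|X|^4\geq0$, Lemma \ref{moment} applies. Hence $\disc(\Uc_\lambda)$ is global.

\item Step (3) with $C$ empty shows that $\disc(\Vc_\lambda)$ is global. This discriminant is the same at all points of the connected scheme $B$. The result follows from the decomposition in (2).
\end{enumerate}

\section{Networks\label{net}}

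In this section $W$ is a smooth geometrically connected $k$-scheme. We fix an orthogonal $E$-system $V$ on $W$ which is tame, of even rank and geometrically absolutely irreducible.

\subsection{} A \textit{network} in $W$ is a finite graph with the following data. Each vertex $i\in I$ carries a smooth connected $\kb$-scheme $W_i$ with a morphism to $W_{\kb}$. Each edge joins two distinct vertices $i,j$, and carries a point of $W_i$ and a point of $W_j$ with the same image. Multiple edges are allowed. As in \ref{surface}, we set $M=\bigoplus_iM_i$ with $M_i=H^0(W_i,V)$, and we let $A$ be the sum of the $u_e$ over all oriented edges.

\begin{prop}\label{pair} Let $N\geq1$ and let $\rho,\rho'\in\Z^I$. There are tuples $R,R'$ of positive integers, congruent to $\rho,\rho'$ modulo $N$ and with $r_i=r_i'$ whenever $\rho_i=\rho_i'$, such that
$$\det(R-A_\lambda)\det(R'-A_\lambda)$$
is global on the set of places where it is nonzero.
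\end{prop}

If $\dim M$ is odd, add an isolated copy of a vertex with $\dim M_i$ odd. This multiplies the determinants by nonzero integers.

By Lemma \ref{bertini}, we can replace each $W_i$ by a curve on which the points carried by the edges are distinct. The space $M_i$ is unchanged at one place, hence at all places by \ref{recall}. Glue these curves along the edges. By Lemma \ref{bertini} again, the resulting nodal curve is closed in a smooth surface $U\to W$ on which $V$ remains geometrically absolutely irreducible. Embedded resolution on surfaces gives a compactification $S$ of $U$ as in \ref{surface}, defined over a finite extension of $k$, with the same $M$ and $A$.

We next replace $(S,C)$ by $(S_f,C^+)$ for some $f$ in $B_C$. The cover is totally ramified along a divisor meeting $U$, so the monodromy of $V$ is unchanged. By \eqref{euler}, the number $\chi(S,\Kc)$ is now even.

Let $n_i\in[0,N-1]$ be congruent to $\rho_i+C_i^2$ modulo $N$. Blow up $n_i$ points of $C_i\cap U$ other than the nodes, for each $i$, and let $\mathcal{E}$ be the exceptional divisor. The Euler characteristic changes by a multiple of the rank of $V$, so it remains even. Let $H$ be ample on $S$. For $a$ and then $a'$ large, the line bundle $\Lc=\Ow(Na'(aH-\mathcal{E}))$ satisfies the conditions of \ref{cover} for the strict transform of $C$. It gives
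$$r_i=2Na'(aH\cdot C_i-n_i)-C_i^2+n_i\equiv\rho_i\pmod N.$$
Do the same for $\rho'$, with the same $a$ and $a'$. We conclude by multiplying the two families given by Proposition \ref{global}.

\subsection{\label{schur}} Suppose that $I=\{0\}\sqcup J$ and that $\dim M_0=1$. Treat the $r_i$ as indeterminates. Let $R_J,A_J$ be the blocks of $R,A$ indexed by $J$, and set $P_\lambda=\det(R_J-A_{J,\lambda})$. The formula
$$\det(R-A_\lambda)=P_\lambda\cdot(r_0-x_\lambda)$$
defines a rational function $x_\lambda$ in the variables $(r_j)_{j\in J}$, with coefficients in $E_\lambda$. Explicitly $x=A_{0J}(R_J-A_J)^{-1}A_{J0}$. Its expansion in the $r_j^{-1}$ is a sum over the closed walks at $0$ which do not otherwise visit $0$. Each walk contributes the scalar by which it acts on $M_0$, multiplied by $r_j^{-1}$ for each visit to a vertex $j\in J$.

A \textit{pendant} is an additional vertex $j$, joined only to $0$, with $\dim M_j=1$. Its \textit{weight} is the scalar $A_{0j}A_{j0}$.

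\begin{prop}\label{density} In the situation of \ref{schur}, assume the following.
\begin{enumerate}
\item[(a)] There are pendants whose weights $\kappa_1,\dots,\kappa_h$ lie in $E$, are independent of $\lambda$, and span $E$ over $\Q$.
\item[(b)] As $\lambda$ runs over $\mathbb{L}$, the pairs $(P_\lambda,x_\lambda)$ have coefficients in $\Qb\subset\Qb_\lambda$ and are finite in number.
\end{enumerate}
Then $x_\lambda$ has coefficients in $E$ and is independent of $\lambda$.
\end{prop}

Attach two copies of each pendant, with variables $s_1,\dots,s_{2h}$. The determinant of the enlarged network is
$$s_1\cdots s_{2h}\,P_\lambda\cdot(\tau-x_\lambda),\qquad\text{where }\tau=r_0-\sum_{j=1}^h\kappa_j\left(\frac1{s_j}+\frac1{s_{h+j}}\right).$$
Every element of $\Q_\ell$ has the form $1/s+1/s'$ with $s,s'$ nonzero in $\Z_\ell$. So, by (a), the function $\tau$ takes every value in $E_\lambda$ at points with coordinates in $\Z_\ell$, for $\lambda$ above $\ell$.

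By (b), some nonzero polynomial $P$ with integer coefficients is divisible by all the $P_\lambda$. The $x_\lambda$ have no pole where $P\neq0$. Suppose given, for each $\ell$ in a nonempty finite set of primes, two points with coordinates in $\Z_\ell$ which have the same $J$-coordinates and at which $Ps_1\cdots s_{2h}\neq0$. Proposition \ref{pair} provides two integral points, as close as we wish to the given ones and again with the same $J$-coordinates. It also provides $d\in E^\times$ such that
\begin{equation}\label{square}
(\tau-x_\lambda)(\tau'-x_\lambda)\in dE_\lambda^{\times2}\cup\{0\}\quad\text{for all }\lambda.
\end{equation}
Here $\tau,\tau'\in E$ are the values of $\tau$ at the two integral points, and $x_\lambda$ is evaluated at their common $J$-coordinates.

We claim the following. \textit{Let $K$ be a finite extension of $E$, and let $\xi$ be a rational function over $K$. Suppose that $x_\nu=\xi$ for all $\nu$ in a set $\Omega$ of places of $K$ of positive upper Dirichlet density. Then $x_\mu=\xi$ for every place $\mu$ of $K$ such that $E$ is dense in $K_\mu$.}

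By Chebotarev's theorem, the subgroup of $K^\times/K^{\times2}$ formed by the classes which are squares at all places of $\Omega$ is finite. Let $\ell$ be the prime below $\mu$. Choose a finite set $\Sigma$ of places of $K$ prime to $\ell p$, such that each nontrivial element of this subgroup is a nonsquare at some place of $\Sigma$. An element of $K^\times$ which is a square at all places of $\Omega\cup\Sigma$ is then a square in $K$.

Set $\psi_\nu(\tau)=(\tau-x_\nu)(\tau-\xi)$, and assume that $x_\mu\neq\xi$. At $\ell$, choose $J$-coordinates at which $P\neq0$ and $x_\mu\neq\xi$. The polynomial $\psi_\mu$ then has two simple roots in $K_\mu$. So it takes a nonzero square value, for $\tau$ large, and a nonsquare value, for a suitable $\tau$ near a root. Choose the two points at $\ell$ so as to realize these values. At each prime below $\Sigma$, choose the two points equal, and such that $\psi_\nu(\tau)\neq0$ for the places $\nu\in\Sigma$ above that prime.

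For sufficiently close integral points, consider
$$\delta=d(\tau-\xi)(\tau'-\xi)\in K^\times.$$
By \eqref{square}, it agrees with $\psi_\nu(\tau)\psi_\nu(\tau')$ modulo squares at every place $\nu$ where this product is nonzero. It is thus a square at the places of $\Omega$, where $\psi_\nu=(\tau-\xi)^2$. It is a square at the places of $\Sigma$, where $\tau$ and $\tau'$ are close. But it is not a square at $\mu$. This contradiction proves the claim.

Now let $K$ be a finite Galois extension of $E$ containing the coefficients occurring in (b). Some value $\xi$ is taken on a set of places of $K$ of positive upper density. By the claim, $x_\mu=\xi$ for every $\mu$ above a place $\lambda$ of $E$ which splits completely in $K$. All the $E$-embeddings $K\to E_\lambda$ therefore send $\xi$ to $x_\lambda$, so $\xi$ has coefficients in $E$. The split places have positive density, and the claim applied with $K=E$ gives $x_\lambda=\xi$ for all $\lambda$.

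\section{Independence of $\ell$\label{indep}}

\subsection{} The next statement involves no lifting hypothesis.

\begin{teo}\label{rigid} Consider a diagram with $Y$ geometrically connected, and a tame, pure, geometrically irreducible compatible system $L$ on $Y$. If $\Ac$ has finite dimension over $\Qb$, then for every $a\in\Ac$ the trace $\Tr(a\,|\,M_\lambda)$ lies in $\Qb$ and is independent of $\lambda$.
\end{teo}

The algebra $\Ac$ has finitely many simple modules, and $\dim M_\lambda$ is constant. So the linear forms $\Tr(\,\cdot\,|\,M_\lambda)$ take values in $\Qb$ and are finite in number. By \ref{diagram}, it is enough to compare them on $\varphi^mw$, for a path $w$ and for $m$ large. We do so in \ref{orth} and \ref{general}.

\subsection{\label{orth}} Assume first that each $L_\lambda$ carries a nondegenerate symmetric pairing $b$, and that the rank $n$ is even. Set $W=Y\times Y$ and $V=L\boxtimes L$. Let $E$ be the number field generated by the traces of $V$, that is, by the products $t_m(a)t_m(a')$ for $m\geq1$ and $a,a'\in Y(k_m)$.

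\begin{enumerate}
\item \textit{The family $V$ descends to an orthogonal $E$-system.} The sheaf $V_\lambda$ is geometrically irreducible, and its character has values in $E_\lambda$ by Chebotarev's theorem. So its monodromy group spans a central simple $E_\lambda$-algebra. The geometric fundamental group of the diagonal acts semisimply, with a single line of invariants. The projector onto this line belongs to the $E_\lambda$-span of that group, and has rank one. The algebra is therefore split, and $V_\lambda$ descends to $E_\lambda$. So does its invariant form, which is unique up to a scalar. We are thus in the setting of Section \ref{net}. The computations below are made over $\Qb_\lambda$.

The traces of $V$ even span $E$ over $\Q$. Otherwise we would get a linear relation between the images of the trace function of $V$ under the different embeddings $E\to\Qb_\ell$. These are the trace functions of pairwise nonisomorphic irreducible sheaves, so no such relation exists.

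\item \textit{Pendants.} Let $\Fr$ be the $\kb$-linear Frobenius endomorphism. For $m\geq0$, let $\Gamma_m$ be the scheme $Y_{\kb}$, mapped to $W_{\kb}$ by $y\mapsto(\Fr^my,y)$. Let $\theta^m:\Fr^{m*}L\to L$ be the canonical isomorphism. The space $H^0(\Gamma_m,V)$ is the line spanned by the section $c_m$ such that
$$b(c_m,\alpha\otimes\beta)=b(\theta^m\alpha,\beta).$$
We have $b(c_m,c_m)=n$. At a point $(a,a)$ with $a\in Y(k_m)$, we have $b(c_m,c_0)=t_m(a)$.

We take $\Gamma_0$ as the vertex $0$. Joining $\Gamma_m$ to it at $(a,a)$ gives a pendant of weight $t_m(a)^2/n^2$. Joining it at both $(a,a)$ and $(a',a')$ gives the weight $(t_m(a)+t_m(a'))^2/n^2$. By (1), these weights span $E$. So condition (a) of Proposition \ref{density} holds.

\item \textit{The network of a path.} Let $w$ be the operator of a path $i_0\to\cdots\to i_l$, with edges $e_1,\dots,e_l$. Since $\varphi$ maps $M_{\Fr(i)}$ to $M_i$, the trace of $\varphi^mw$ vanishes unless $i_l=\Fr^m(i_0)$, which we assume. Choose $z\in Z^{i_0}(\kb)$ and set $y=g(z)$. As $m$ is large, we can choose $a\in Y(k_m)$ with $t_m(a)\neq0$.

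Let $N_j$ be the scheme $Z^{i_j}$, mapped to $W_{\kb}$ by $(g,y)$. Then $H^0(N_j,V)=M_{i_j}\otimes L_y$. Consider the cyclic network with successive vertices
$$\Gamma_0,\ N_0,\ N_1,\ \dots,\ N_l,\ \Gamma_m.$$
The first edge joins $y\in\Gamma_0$ to $z\in N_0$. The edge from $N_{j-1}$ to $N_j$ is given by a point of the component defining $e_j$, and its operator is $u_{e_j}\otimes1$. The next edge joins $\Fr^mz\in N_l$ to $y\in\Gamma_m$. The last edge joins $\Gamma_m$ to $\Gamma_0$ at $(a,a)$.

Let $(v_\alpha)$ be an orthonormal basis of $M_{i_0}$. The projection of $c_0$ to $H^0(N_0,V)$ is
$$c=\sum_\alpha v_\alpha\otimes v_\alpha(z).$$
Since $\theta^m(v(\Fr^mz))=(\varphi^mv)(z)$ for $v\in M_{i_l}$, and since $\varphi$ is an isometry, the projection of $c_m$ to $H^0(N_l,V)$ is $(\varphi^{-m}\otimes1)c$. Moreover
\begin{equation}\label{contract}
b((u\otimes1)c,c)=\Tr(u)\quad\text{for }u\in\End(M_{i_0}).
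\end{equation}

\item \textit{Conclusion.} Cut a closed walk in this network at its visits to $\Gamma_0$ and $\Gamma_m$. In the bases $c_0,c_m$, each piece acts by a scalar. For the edge at $(a,a)$ this scalar is $t_m(a)/n$. For a piece passing through the $N_j$, formula \eqref{contract} shows that it is
$$n^{-1}\Tr(\varphi^{\epsilon m}w'\varphi^{-\epsilon'm}\,|\,M_\lambda),$$
with $w'$ a path and $\epsilon,\epsilon'\in\{0,1\}$. A closed walk avoiding $\Gamma_0$ and $\Gamma_m$ has trace $n\Tr(w'\,|\,M_\lambda)$ for a path $w'$. The coefficients of the determinants in \ref{schur} are universal polynomials in the traces of closed walks. They are therefore algebraic and determined by the form $\Tr(\,\cdot\,|\,M_\lambda)$, so condition (b) holds.

By Proposition \ref{density}, the function $x_\lambda$ is independent of $\lambda$. The coefficient of $\prod_{j\in J}r_j^{-1}$ in its expansion comes from the two walks around the cycle. These are mutually adjoint, so this coefficient is
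$$2n^{-2}\,t_m(a)\,\Tr(\varphi^mw\,|\,M_\lambda).$$
Since $t_m(a)\neq0$, Theorem \ref{rigid} follows in the present case.
\end{enumerate}

\subsection{\label{general}} We now consider an arbitrary $L$. Let $G$ be an elliptic curve over $k$ with a rational point of order $4$, for instance $v^2+uv-cv=u^3-cu^2$ with $c\neq0,-1/16$. Let $\varepsilon\in G(k)$ have order $2$, and let $\mathcal{X}$ be the Lang sheaf of a character of order $4$ of $G(k)$. On $Y^2\times G^2$, consider the free involution and the system
$$\sigma(y,y',a,a')=(y',y,-a,a'+\varepsilon),\qquad F=L\boxtimes L^\vee\boxtimes\mathcal{X}\boxtimes1.$$
Let $\widehat{Y}$ be the quotient by $\sigma$, and let $\widehat{L}$ be the direct image of $F$ on $\widehat{Y}$. It is tame, pure and of even rank. Evaluation defines a perfect pairing of $F$ with $\sigma^*F$. This pairing is unchanged when $\sigma$ exchanges the two factors, so it induces a nondegenerate symmetric pairing on $\widehat{L}$. Since $\mathcal{X}^2$ is geometrically nontrivial, $F$ and $\sigma^*F$ are not geometrically isomorphic. Hence $\widehat{L}$ is geometrically irreducible.

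For $m$ large, choose $y\in Y(k_m)$ with $t_m(y)\neq0$. Let $a\in G(k_m)$, and let $\zeta$ be the trace of $\mathcal{X}$ at $a$. Mapping $Z_0$ to $\widehat{Y}$ by $(g,y,a,0)$ gives a diagram over $k_m$, whose space of sections is
$$\widehat{M}=(M\otimes L^\vee_y\otimes\mathcal{X}_a)\oplus(M^\vee\otimes L_y\otimes\mathcal{X}_a^{-1}).$$
On $M^\vee$, the operator $u_e$ is the transpose of $u_{\bar e}$, and $\varphi$ is the transpose of $\varphi^{-1}$. The Frobenius operators on the other tensor factors satisfy polynomials independent of $\lambda$. So the algebra of this diagram has finite dimension. By \ref{orth}, the number
$$\zeta\,\overline{t_m(y)}\,\Tr(\varphi^mw\,|\,M_\lambda)+\zeta^{-1}\,t_m(y)\,\Tr(\varphi^mw\,|\,M_\lambda^\vee)$$
is independent of $\lambda$. The trace map $G(k_m)\to G(k)$ is surjective, so we can take $\zeta=1$ and $\zeta=\sqrt{-1}$. Solving the two resulting equations completes the proof of Theorem \ref{rigid}.

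\begin{teo}\label{lifted} Let $k$ be a finite field of odd characteristic, let $Y$ be a smooth $k$-scheme, and let $g:Z\to Y$ be of finite type. Suppose given a proper surjection $Z_0\to Z$ and a surjection $Z_1\to Z_0\times_ZZ_0$ such that $Z_1\rightrightarrows Z_0\to Y$ is a liftable diagram. Let $L,L'$ be compatible, tame, geometrically semisimple lisse sheaves on $Y$. Then Frobenius has the same characteristic polynomial on $H^0(Z_{\kb},g^*L)$ and on $H^0(Z_{\kb},g^*L')$.
\end{teo}

A Jordan--H\"older filtration of $L$ or $L'$ splits over $\kb$, so each polynomial is a product over the constituents. By Clifford theory and \cite[1.3.4]{De80}, each constituent of $L$ is the direct image of a sheaf $L_1\otimes\alpha^{\deg}$ on a connected component $Y'$ of some $Y_{k_m}$. Here $Y'$ is geometrically connected over $k_m$, the sheaf $L_1$ is geometrically irreducible with determinant of finite order, and $\alpha$ is algebraic. By \ref{recall}(1) and Chebotarev's theorem, the constituents of $L'$ are obtained by replacing each $L_1$ by its companion.

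The twist and the direct image modify the two polynomials in the same way. Over $\kb$, the diagram above $Y'$ is a union of connected components of the given one, so it is liftable. We may therefore assume that $Y$ is geometrically connected, and that $L,L'$ are members of a tame, pure, geometrically irreducible compatible system.

Sections of a sheaf descend along proper surjections, so $H^0(Z_{\kb},g^*L_\lambda)$ is the kernel of $d_0^*-d_1^*$ on $M_\lambda$. By Proposition \ref{finite}, the algebra $\Ac$ has finite dimension, and
$$\Tr(\varphi^m\,|\,H^0(Z_{\kb},g^*L_\lambda))=\Tr(\varphi^m\Pi\,|\,M_\lambda)$$
for all $m\geq0$. The right side is independent of $\lambda$ by Theorem \ref{rigid}.

\subsection{} We prove Theorem \ref{sections} by noetherian induction on $T$. It is enough to treat a dense open subset of an integral $T$. If the generic point has positive characteristic, we make $N$ divisible by that characteristic.

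Otherwise, Chow's lemma and resolution of singularities provide, over the generic point, proper surjections $Z_0\to Z$ and $Z_1\to Z_0\times_ZZ_0$ with smooth quasi-projective sources. They also provide smooth projective compactifications of $Y$, $Z_0$ and $Z_1$ with strict normal crossings boundaries. These data spread out over a dense open subset $T'$ of $T$ which is smooth over $\Z$. Every $\kb$-point of $T'$ lifts to $\Ow$. So the diagram above any point of $T'(k)$ is liftable, and Theorem \ref{lifted} applies once $N$ is even.

For Corollary \ref{arith}, enlarge $N$ so that $Y[1/N]$ has a smooth projective compactification with relative strict normal crossings boundary. By \ref{good}, the restrictions of $L,L'$ to the fibers of characteristic prime to $N\ell\ell'$ are tame and geometrically semisimple. It remains to apply Theorem \ref{sections} to $Z\to Y\times T$, together with proper base change.

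\subsection{} We finally prove Theorem \ref{main}. As before, we may assume that $T$ is integral with generic point of characteristic $0$, and we may shrink $T$. The set of points with geometrically normal fiber is constructible, so we may assume that the generic fiber is normal. Spreading out a resolution of it, we obtain a proper morphism $f:Y\to X$ which is birational on each fiber, with $Y$ smooth and quasi-projective over $T$. Let $N$ be given by Theorem \ref{sections} for the base $X$, the smooth $X$-scheme $Y\times_TX$, and the graph $Y\to Y\times_TX$ of $f$.

Let $L$ be a sheaf as in the statement. We restrict $f$ to the component of $X_k$ which carries it. By normality, the geometric fibers of $f$ are connected. So $f^*L$ is irreducible and tame, with determinant of finite order. Let $L'$ be its companion at a place $\lambda'$, given by \ref{recall}(1). Both sheaves are pure, hence geometrically semisimple. For every closed point $x$, Theorem \ref{sections} shows that the Frobenius of $x$ has the same characteristic polynomial on
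$$H^0(f^{-1}(\overline{x}),L')\qquad\text{and}\qquad H^0(f^{-1}(\overline{x}),f^*L)=L_{\overline{x}}.$$

In particular the first space has dimension equal to the rank of $L'$, so $L'$ is constant on $f^{-1}(\overline{x})$. The same holds for the finite quotients of a lattice in $L'$. By proper base change, these are constant above the strict henselization at $\overline{x}$. Their direct images are therefore locally constant near $x$, and pull back to the given quotients. Hence $f_*L'$ is lisse, with stalk $H^0(f^{-1}(\overline{x}),L')$ at $\overline{x}$. It is compatible with $L$ at every closed point, which proves Theorem \ref{main}.

\end{document}
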